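\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\bC}{\mathbf C}

\title{Every large integer is a sum of two very smooth numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study representations of an integer as a sum of two integers without large prime factors. We show that every sufficiently large $N$ is a sum of two positive integers whose prime factors are at most $\exp\big((\log N)^{1/2}(\log\log N)^3\big)$. This answers in a strong form a question of Erd\H{o}s, who asked for the bound $N^\varepsilon$. Up to the power of $\log\log N$, it matches the theorem of Balog and S\'ark\"ozy for three summands. The proof combines a second moment estimate with the zero-free half-plane for Dirichlet $L$-functions obtained in a recent preprint of OpenAI.
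\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $P^+(n)$ denote the largest prime factor of $n$, and call $n$ \emph{$Y$-smooth} if $P^+(n)\le Y$. Additive problems with three smooth variables can be treated by the circle method. Balog and S\'ark\"ozy \cite{BS} showed that every large $N$ can be written as $n_1+n_2+n_3$ with
\begin{equation}\label{eq:ternary}
P^+(n_1n_2n_3)\le \exp\big(3\sqrt{\log N\log\log N}\big),
\end{equation}
and Harper \cite{Harper} counted the solutions of $n_1+n_2=n_3$ in integers up to $x$ that are $(\log x)^C$-smooth.

The problem with two summands has been more resistant. Define
\[
F(N):=\min\{P^+(n_1n_2): n_1+n_2=N,\ n_1,n_2\ge1\}.
\]
Erd\H{o}s asked whether $F(N)\le N^\varepsilon$ for all large $N$, and a bound of the shape \eqref{eq:ternary} has been conjectured; see \cite{EG,Sarkozy}. The best bound that we know of in the literature is Balog's \cite{Balog},
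\[
F(N)\ll_\varepsilon N^{4/(9\sqrt e)+\varepsilon},\qquad 4/(9\sqrt e)=0.2695\ldots.
\]

There are two obstacles. First, if $N\equiv3\bmod 4$ is prime, then one of $n_1,n_2$ is a quadratic nonresidue modulo $N$. Any bound for $F(N)$ is therefore a bound for the least nonresidue. This obstacle is removed by the following recent result.

\begin{theorem}[OpenAI \cite{QRH}]\label{thm:qrh}
No Dirichlet $L$-function, including $\zeta(s)$, has a zero with $\operatorname{Re}s>7/8$.
\end{theorem}

Second, the problem is binary, so the circle method does not apply directly even with good information on zeros. For binary problems with a small shift, Helfgott and Radziwi\l\l{} \cite{HR} and Pilatte \cite{Pilatte} developed a method based on long closed walks in divisibility graphs. OpenAI \cite{Dilation,PD} extended it to save arbitrary powers of the logarithm and to treat the prime factors of $p-1$, and Walsh \cite{Walsh} applied graph methods to shifted convolutions of divisor functions. In our problem the shift $N$ is as large as the variables. Moreover, integers as smooth as those in \eqref{eq:ternary} have density $\exp(-(\log N)^{1/2+o(1)})$, so logarithmic savings do not suffice.

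In this paper we prove the following theorem.

\begin{theorem}\label{thm:main}
Every sufficiently large integer $N$ is a sum of two positive integers $n_1,n_2$ with
\[
P^+(n_1n_2)\le\exp\big((\log N)^{1/2}(\log\log N)^3\big).
\]
\end{theorem}

\begin{remark}
Theorem \ref{thm:main} answers Erd\H{o}s's question and attains the conjectured exponent $1/2$. It falls short of the shape \eqref{eq:ternary} in the power of $\log\log N$. The proof depends on Theorem \ref{thm:qrh}, which we quote from a preprint. Any fixed zero-free half-plane would do after a change of numerical constants, and all other inputs are standard published results.
\end{remark}

The proof begins with Linnik's dispersion method, which leads to a determinant equation. Following \cite{Dilation,PD}, we view the solutions as the edges of a graph on pairs of integers and estimate a high moment of this graph. The use of auxiliary primes of two sizes, and of a Diophantine condition on the vertices, also comes from that work.

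Our treatment of the moment is different. We take the small auxiliary primes below $\log N$, so that they generate a group of slow growth. We then show that divisibility by the large auxiliary primes selects, in effect, a random submatrix of a fixed matrix. The norm of a random submatrix can be bounded as in \cite{RV,Tropp08}, with no need to classify walks. This gives a saving of $\exp(-(\log N)^{1/2-o(1)})$.

In Section \ref{sec:main} we state the second moment estimate and deduce Theorem \ref{thm:main}. In Section \ref{sec:dispersion} we split the second moment into four sums and estimate three of them. Section \ref{sec:characters} treats the fourth sum and the weights, and contains every use of Theorem \ref{thm:qrh}.

\section{Statement of the second moment estimate and proof of the main theorem}\label{sec:main}

\subsection{Second moment setup}

We look for a representation
\[
N=mq+ab,
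\]
where $q,a,b$ are smooth and $m$ lies in a set $\cM$ of small multipliers. To each $q$ we attach the family of integers $N-mq$ with $m\in\cM$. We count the members of this family with a weight $\alpha_1*\beta$ supported on smooth numbers, where $*$ is Dirichlet convolution. We compare this count with the one for $\alpha_0*\beta$, where $\alpha_0$ is a model that a sieve can handle. A second moment estimate shows that the two counts are close for almost every $q$. The saving is large enough that we may then restrict $q$ to smooth numbers.

\subsection{Conventions and notation}

Throughout, $N\to\infty$ and implied constants are absolute. The letters $p,p',\pi$ denote primes, and $e(x)=e^{2\pi i x}$ with the usual constant $\pi$. For a real number, $\|\cdot\|$ is the distance to the nearest integer. For a vector it is the Euclidean norm, and for a matrix the operator norm. Write $L=\log N$ and $L_2=\log\log N$, and put
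\[
Y=\exp(L^{1/2}L_2^3),\qquad y=\frac{L}{L_2^{4/3}},\qquad K=\Big\lfloor\frac{L^{1/2}}{L_2^{11/6}}\Big\rfloor,\qquad \ell=\Big\lceil\frac yK\Big\rceil .
\]

Let $\mathcal R$ be the set of primes in $(y,2y]$, and let $R=|\mathcal R|\sim y/L_2$. The products of $K$ distinct primes from $\mathcal R$ lie in $K$ dyadic intervals. We choose $H\in[y^K,(2y)^K]$ so that the set $\cS$ of such products in $(H,2H]$ satisfies $|\cS|\ge K^{-1}\binom RK$. Define
\[
\Delta=\frac{|\cS|^2}{H},\quad Q=H^7,\quad P=Q^{200},\quad M=HP,\quad Z=8M.
\]
We have $\Delta\ge K^{-2}(R^2/2yK^2)^K$ and $R^2/yK^2\sim L_2^{1/3}$, so
\begin{equation}\label{eq:Delta}
\Delta^{1/K}\to\infty .
\end{equation}
Since $\log P\asymp\log H\sim KL_2$, we also have
\begin{equation}\label{eq:sizes}
P^{\ell}=N^{o(1)},\qquad \log P=o(L^{1/2}),\qquad \log P=o(\ell),\qquad Z=Y^{o(1)}.
\end{equation}
Note that $L=e^{o(K)}$ and $e^{K}=H^{o(1)}$.

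Let $\cP$ be the set of primes in $(P,2P]$, and let
\[
\cM=\{sp:s\in\cS,\ p\in\cP\}\subset(M,4M],\qquad B=N^{1/20},\qquad A=\frac N{2B}.
\]
We call a positive integer \emph{reduced} if it is coprime to $N$ and has no prime factor up to $Z$. The natural size of our second moment is
\begin{equation}\label{eq:cN}
\cN:=\frac{|\cM|^2N}{M}=\frac{\Delta|\cP|^2N}{P}\ge\frac{\Delta NP}{L}.
\end{equation}

\subsection{Statement of the second moment theorem}

\begin{theorem}\label{thm:moment}
Suppose that $N$ has no prime factor up to $Y$. Let $\alpha,\beta:\Z\to[-1,1]$ be supported on reduced integers in $(A,2A]$ and $(B,2B]$ respectively. Suppose that
\begin{equation}\label{eq:hyp}
\Big|\sum_{\substack{a\in I\\ a\equiv c\bmod k}}\alpha(a)\Big|\le\frac AP
\end{equation}
for every interval $I$, every $k\le Q^2$ and every $c$. Let $G=\alpha*\beta$, extended by zero to $\Z$. Then
\[
\sum_{q\in\Z}\Big(\sum_{m\in\cM}G(N-mq)\Big)^2\ll e^{-K}\cN .
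\]
\end{theorem}

\subsection{Proof of Theorem \ref{thm:main}}

We first reduce to the case where $N$ has no prime factor up to $Y=Y(N)$. If $N$ is $Y$-smooth, take a prime $p\mid N$ and write $N=N/p+(p-1)N/p$. Otherwise write $N=N_0N_1$, where $N_0$ is the largest $Y$-smooth divisor of $N$. Then $N_1>Y(N)$ is large and has no prime factor up to $Y(N_1)\le Y(N)$. A representation of $N_1$, multiplied by $N_0$, gives one of $N$. \emph{For the rest of the paper, $N$ has no prime factor up to $Y$.}

For $N^{1/20}\le X\le N$, let $u=\lceil2\log X/\log Y\rceil$, let $\mathcal Q_X$ be the set of primes in $(X^{1/u},(3X/2)^{1/u}]$, and define
\[
f_X(n)=\frac1{u!}\#\{(p_1,\dots,p_u)\in\mathcal Q_X^u:p_1\cdots p_u=n\},\qquad |f_X|=\sum_nf_X(n).
\]
Then $0\le f_X\le1$. Since $Y^{1/3}\le X^{1/u}\le Y^{1/2}$, the function $f_X$ is supported on reduced $Y$-smooth integers in $(X,3X/2]$.

Let $\beta=f_B$ and $D=A/Y^{1/2}$. For $a\in(A,2A]$ define
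\[
\alpha_1(a)=\frac1{|f_D|}\sum_{dp=a}d\,f_D(d)\log p,\qquad
\alpha_0(a)=\mathbf 1_{a\text{ reduced}}\prod_{p\le Z}\Big(1-\frac1p\Big)^{-1},
\]
and let both vanish elsewhere. The primes $p$ occurring in $\alpha_1$ are $\asymp Y^{1/2}$, so $\alpha_1$ is supported on reduced $Y$-smooth integers. Finally, with $X_0=N/(100M)$, let
\[
\Sigma_i=\sum_{m\in\cM}\sum_qf_{X_0}(q)\,(\alpha_i*\beta)(N-2mq)\qquad(i=0,1).
\]
The following lemma is proven in Section \ref{sec:weights}.

\begin{lemma}\label{lem:weights}
We have $\max|\alpha_1-\alpha_0|\le e^{o(K)}$, and $\alpha_1-\alpha_0$ satisfies \eqref{eq:hyp}. Moreover,
\[
\Sigma_0\ge e^{-o(K)}|\cM|N/M .
\]
\end{lemma}

Apply Theorem \ref{thm:moment} to $\alpha=(\alpha_1-\alpha_0)/\max(1,\max|\alpha_1-\alpha_0|)$. By Cauchy--Schwarz in $q$,
\[
|\Sigma_1-\Sigma_0|\le e^{o(K)}(N/M)^{1/2}(e^{-K}\cN)^{1/2}=e^{-K/2+o(K)}|\cM|N/M .
\]
Hence $\Sigma_1>0$. Thus $N=2mq+ab$ with $m\in\cM$ and with $q,a,b$ in the supports of $f_{X_0},\alpha_1,\beta$. Both summands are positive and $Y$-smooth, which proves Theorem \ref{thm:main}. \qed

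\section{Proofs of the dispersion estimates}\label{sec:dispersion}

In this section we reduce Theorem \ref{thm:moment} to bounds for four sums $S_1,\dots,S_4$. After the setup in Section \ref{sec:setup} and the lemmas of Sections \ref{sec:lattices} and \ref{sec:matrix}, we estimate $S_1$, $S_2$ and $S_3$. The sum $S_4$ is estimated in Section \ref{sec:S4}.

\subsection{Notation and setup}\label{sec:setup}

Expanding the square in Theorem \ref{thm:moment} gives
\begin{equation}\label{eq:expanded}
\sum_{m,m'\in\cM}\sum_{q\in\Z}G(N-mq)G(N-m'q).
\end{equation}
We always write $m=sp$ and $m'=s'p'$. Let $k_0=\lceil10K/L_2\rceil$, and let $\mathcal A$ be the set of $(s,s')\in\cS^2$ for which $\gcd(s,s')$ has fewer than $k_0$ prime factors. Let $S_1$ be the part of \eqref{eq:expanded} with $p=p'$ or $(s,s')\notin\mathcal A$.

Suppose that $p\ne p'$. Then $(ab,a'b')=(N-mq,N-m'q)$ for some $q\in\Z$ if and only if
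\begin{equation}\label{eq:conditions}
t:=\frac{ma'b'-m'ab}{N}\in\Z,\qquad s\mid N-ab,\qquad s'\mid N-a'b',
\end{equation}
and $t=m-m'$. Indeed, this last equation says that $m'(N-ab)=m(N-a'b')$, which forces $p\mid N-ab$.

We detect $t=m-m'$ with additive characters. Let $\mathfrak M\subset\mathbb R/\Z$ be the set of $\theta$ within $Q/P$ of a fraction with denominator at most $Q$, and put
\[
\kappa_0(n)=\int_{\mathfrak M}e(\theta n)\,d\theta,\qquad \kappa_1(n)=\int_{(\mathbb R/\Z)\setminus\mathfrak M}e(\theta n)\,d\theta .
\]
These functions are real and even, and
\begin{equation}\label{eq:kappa}
\kappa_0(n)+\kappa_1(n)=\mathbf 1_{n=0},\qquad|\kappa_0|\le|\mathfrak M|\le 2Q^3/P,\qquad|\kappa_1|\le1.
\end{equation}
Therefore \eqref{eq:expanded} equals $S_1+S(\kappa_1)+S(\kappa_0)$, where
\[
S(\kappa)=\sum_{(s,s')\in\mathcal A}\ \sum_{\substack{p,p'\in\cP\\p\ne p'}}\ \sum_{\substack{a,b,a',b'\\ \eqref{eq:conditions}}}\alpha(a)\beta(b)\alpha(a')\beta(b')\,\kappa(t-m+m').
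\]

To each term we attach the two vectors
\begin{equation}\label{eq:zw}
z=(pa',b),\qquad w=(p'a,b').
\end{equation}
For coprime $z_1,z_2$ let $\xi(z)=N\overline{z_1}/z_2\in\mathbb R/\Z$, where $\overline{z_1}$ is the inverse of $z_1$ modulo $z_2$. A \emph{vertex} is a pair $z\in\Z^2$ such that
\[
PA<z_1\le4PA,\qquad B<z_2\le2B,\qquad\gcd(z_1,z_2)=1,\qquad z_2\text{ is reduced},
\]
and
\begin{equation}\label{eq:good}
\|h\xi(z)\|>P^{-3/4}\quad\text{for all integers }1\le h\le P^{1/4}.
\end{equation}
Let $\cV$ be the set of vertices. We write $S(\kappa_1)=S_2+S_3$, where $S_3$ consists of the terms with $z,w\in\cV$, and we put $S_4=S(\kappa_0)$. Theorem \ref{thm:moment} follows from Propositions \ref{prop:S1}, \ref{prop:S2}, \ref{prop:S3} and \ref{prop:S4}, which show that each $S_i$ is $O(e^{-K}\cN)$.

To study $S_3$, fix a partition $\cP=\cP_1\sqcup\cP_2$. All our estimates are uniform in the partition. A \emph{link} from $(z,p)\in\cV\times\cP_1$ to $(w,p')\in\cV\times\cP_2$ is a pair $(s,s')\in\mathcal A$ such that
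\begin{equation}\label{eq:link}
t=\frac{sz_1w_2-s'w_1z_2}{N}\in\Z,\quad w_1z_2\equiv Np'\bmod s,\quad z_1w_2\equiv Np\bmod s' .
\end{equation}
Its \emph{weight} is $\kappa_1(t-sp+s'p')$. For the vectors \eqref{eq:zw}, the conditions \eqref{eq:link} are equivalent to \eqref{eq:conditions}. The definition of a link does not require that $p\mid z_1$ or $p'\mid w_1$. We will use the following fact twice:
\begin{equation}\label{eq:determined}
z,\ s,\ s'\text{ and }t\text{ determine }w.
\end{equation}
Indeed, $sz_1w_2\equiv Nt\bmod z_2$ fixes $w_2\in(B,2B]$, and then $t$ fixes $w_1$.

We also keep track of the product of the ratios $s/s'$ along a walk. Let
\[
\Gamma=\Big\{\prod_{r\in\mathcal R}r^{e_r}:e_r\in\Z,\ |e_r|\le2\ell\Big\},\qquad|\Gamma|=(4\ell+1)^R=e^{O(y)}.
\]
The \emph{link matrix} $\bC$ has rows $(z,p,\rho)\in\cV\times\cP_1\times\Gamma$ and columns $(w,p',\rho')\in\cV\times\cP_2\times\Gamma$. Its entry is the total weight of the links from $(z,p)$ to $(w,p')$ with $s\rho=s'\rho'$. It has at most $N^2$ rows and at most $N^2$ columns. These definitions are symmetric in rows and columns.

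For $p\in\cP_1$ and $j\in\Z/p\Z$, the \emph{cell} $(p,j)$ is the set of rows $(z,p,\rho)$ with
\begin{equation}\label{eq:cell}
z_1+j\rho z_2\equiv0\bmod p .
\end{equation}
Since $\rho z_2$ is invertible modulo $p$, each row lies in exactly one cell. Let $\Pi_{p,j}$ be the coordinate projection onto this cell. We define cells of columns, and projections $\Pi_{p',j'}$, in the same way.

\subsection{Auxiliary lemmas for lattices}\label{sec:lattices}

The \emph{slope} of a vertex $z$ is $\sigma(z)=z_1/z_2\in\Z/N\Z$. The first condition in \eqref{eq:link} says that $s\sigma(z)=s'\sigma(w)$. Let
\[
\Lambda(z)=\{x\in\Z^2:x_1\equiv\sigma(z)x_2\bmod N\},\qquad|x|=\max\Big(\frac{|x_1|}{PA},\frac{|x_2|}B\Big).
\]
The lattice $\Lambda(z)$ has index $N$, and every vertex satisfies $|z|\le4$.

\begin{lemma}\label{lem:count}
A sublattice of $\Z^2$ of index $n$ contains at most $1+8NP/n$ vertices.
\end{lemma}
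\begin{proof}
Vertices are primitive vectors in the rectangle $[0,4PA]\times[0,2B]$, which has area $4NP$. Order the vertices in the sublattice by argument. Consecutive ones form with the origin triangles of area at least $n/2$. These triangles lie in the rectangle and have disjoint interiors.
\end{proof}

\begin{lemma}\label{lem:basis}
Let $z\in\cV$. There are a basis $\mathbf e_1,\mathbf e_2$ of $\Lambda(z)$ and numbers $U_1,U_2\gg P^{1/4}$ with $U_1U_2\asymp P$ such that $x=u_1\mathbf e_1+u_2\mathbf e_2$ implies $|u_i|\ll U_i|x|$ for $i=1,2$.
\end{lemma}
\begin{proof}
Let $x\in\Lambda(z)$ be nonzero, and put $h=(z_1x_2-z_2x_1)/N\in\Z$. Then $|h|\le3P|x|$. Also $h\xi(z)\equiv x_2/z_2\bmod1$, so $\|h\xi(z)\|\le|x|$. If $h=0$, then $x$ is a multiple of $z$ and $|x|\ge1$. Otherwise \eqref{eq:good} gives $|x|>P^{-3/4}/3$.

Take a reduced basis for the norm $|\cdot|$, and put $U_i=1/|\mathbf e_i|$. By the reduction theory of plane lattices, $U_1U_2\asymp PAB/N\asymp P$ and $|u_i|\ll U_i|x|$. We have just shown that $U_1,U_2\ll P^{3/4}$, and hence $U_1,U_2\gg P^{1/4}$.
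\end{proof}

\subsection{Auxiliary lemmas for the link matrix}\label{sec:matrix}

The first lemma uses the cancellation on the minor arcs.

\begin{lemma}\label{lem:norm}
We have $\|\bC\|\ll P$.
\end{lemma}
\begin{proof}
Write $\bC$ as a sum of $O(H^2)$ matrices, one for each $(s,s')$. For fixed $(s,s')$ the relation $s\rho=s'\rho'$ is one-to-one, so we may ignore $\rho$ and $\rho'$. Split the rows according to $z_2\bmod s$ and the columns according to $w_2\bmod s'$. On each of the $O(H^2)$ resulting blocks, each congruence in \eqref{eq:link} involves only the row or only the column. Thus the nonzero part of each block is a submatrix of
\[
\big(\mathbf 1_{t\in\Z}\,\kappa_1(t-sp+s'p')\big)_{(z,p),(w,p')} .
\]
Since $Q=H^7$, it suffices to show that this matrix has norm $O(H^2P/Q)$.

Its bilinear form at vectors $x,x'$ is
\[
\int_{\theta\notin\mathfrak M}\sum_{z,w}\mathbf 1_{t\in\Z}\,e(\theta t)\Big(\sum_px(z,p)e(-\theta sp)\Big)\Big(\sum_{p'}x'(w,p')e(\theta s'p')\Big)d\theta .
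\]
By Cauchy--Schwarz and Parseval, it is enough to bound the norm of $(\mathbf 1_{t\in\Z}\,e(\theta t))_{z,w}$ for each $\theta\notin\mathfrak M$. This matrix is block diagonal, with one block for each slope of $z$.

In a nonempty block, the vectors $z$ and $\widetilde w=(s'w_1,sw_2)$ lie in one lattice $\Lambda(z)$. They have norm $O(H)$, and $Nt=\det(z,\widetilde w)$. Let $(u_1,u_2)$ and $(v_1,v_2)$ be their coordinates in the basis of Lemma \ref{lem:basis}, oriented positively. Then $t=u_1v_2-u_2v_1$ and $|u_i|,|v_i|\le V_i$, with $V_i\asymp HU_i$. So the block is a submatrix of the tensor product of $(e(\theta u_1v_2))$ and $(e(-\theta u_2v_1))$.

By Dirichlet's theorem there is a fraction $c/k$ in lowest terms with $k\le P/Q$ and $|\theta-c/k|\le Q/(kP)\le k^{-2}$. Since $\theta\notin\mathfrak M$, we have $k>Q$. As $u$ runs over an interval of length $k/2$, the points $\theta u$ are $1/(2k)$-spaced modulo $1$. The large sieve inequality therefore bounds the squared norm of each tensor factor by a constant times
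\[
(V_1/k+1)(V_2+k)=V_1V_2/k+V_1+V_2+k\ll H^2P/Q.
\]
This proves the lemma.
\end{proof}

The next lemma rests on the fact that a row has few neighbours in any one cell.

\begin{lemma}\label{lem:cells}
For all cells $(p,j)$ of rows and $(p',j')$ of columns,
\[
\|\Pi_{p,j}\bC\|^2+\|\bC\Pi_{p',j'}\|^2\le e^{O(K)}\Delta P,\qquad\|\Pi_{p,j}\bC\Pi_{p',j'}\|\le e^{O(K)}.
\]
\end{lemma}
\begin{proof}
Write $\bC=\bC^\sharp-\bC^\flat$, where these matrices are defined with $\mathbf 1_{n=0}$ and $\kappa_0$ in place of $\kappa_1$. Fix a row $(z,p,\rho)$. We claim the following bounds for the sums of the absolute values of its entries:
\[
\begin{array}{c|cc}
&\text{over all columns}&\text{over one cell}\\\hline
\bC^\sharp&O(\Delta P)&e^{O(K)}\\
\bC^\flat&O(\Delta PQ^3)&O(H^2Q^3/P).
\end{array}
\]
By symmetry, the same bounds then hold for a fixed column. The squared norm of a matrix is at most its largest absolute row sum times its largest absolute column sum. Applying this to $\bC^\sharp$ and $\bC^\flat$ separately gives the lemma, since $H^2Q^6\le P$.

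\emph{Sums over all columns.} Fix $(s,s')$. The vertices $w$ allowed by \eqref{eq:link} have the same lattice $\Lambda(w)$. Since $Np$ is invertible modulo $s'$, they also have $w_2$ in a fixed class modulo $s'$. The map $x\mapsto x_2\bmod s'$ is onto on $\Lambda(w)$, because $(0,N)\in\Lambda(w)$. In the coordinates of Lemma \ref{lem:basis}, each $s'\times s'$ square therefore contains $s'$ points of the class. As $U_1,U_2\ge s'$, there are $O(P/H)$ vertices $w$. Summing over $(s,s')$ gives $O(\Delta P)$ triples $(s,s',w)$. For $\bC^\sharp$, the equation $t=sp-s'p'$ determines $p'$. For $\bC^\flat$, there are at most $P$ choices of $p'$, each of weight $O(Q^3/P)$.

\emph{Sums over the cell $(p',j')$.} For fixed $(s,s')$, the vertex $w$ lies in a lattice of index $Np'$. By Lemma \ref{lem:count} there are at most $9$ choices, which gives the bound for $\bC^\flat$.

For $\bC^\sharp$ we have
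\begin{equation}\label{eq:exact}
sz_1w_2-s'w_1z_2=N(sp-s'p').
\end{equation}
The cell condition and $s'\rho'=s\rho$ give $s'w_1\equiv-j'\rho sw_2\bmod p'$. Hence
\[
w_2(z_1+j'\rho z_2)\equiv Np\not\equiv0\bmod p',
\]
so $w_2$ lies in a class modulo $p'$ that does not depend on $(s,s')$.

Let $(s,s',w)$ and $(s_*,s_*',w^*)$ be two solutions. Write $w_2-w_2^*=p'n$, so that $|n|\le B/P$, and put $h=ss_*'-s's_*$. Reducing the two instances of \eqref{eq:exact} modulo $z_2$ and eliminating $p$, we get
\[
ss_*z_1p'n\equiv Np'h\bmod z_2 .
\]
Thus $h\xi(z)\equiv ss_*n/z_2\bmod1$, and so $\|h\xi(z)\|\le4H^2/P$. Since $|h|\le4H^2$, condition \eqref{eq:good} forces $h=0$. All solutions therefore have the same ratio $s/s'$. A pair in $\mathcal A$ with a given ratio is determined by its greatest common divisor, for which there are at most $R^{k_0}=e^{O(K)}$ choices. By \eqref{eq:determined}, each pair gives at most one $w$.
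\end{proof}

For a family of residues $\mathbf j=(j_p)_{p\in\cP}$, define
\[
\Pi=\sum_{p\in\cP_1}\Pi_{p,j_p},\qquad\Pi'=\sum_{p'\in\cP_2}\Pi_{p',j_{p'}},\qquad T(\mathbf j)=\Pi\,\bC\,\Pi'.
\]
The choice $\mathbf j=\mathbf 0$ imposes the conditions $p\mid z_1$ and $p'\mid w_1$ that hold in $S_3$. We first treat a random choice. From now on, $\E$ denotes the average over independent uniform residues $j_p\bmod p$.

We use the matrix Chernoff inequality \cite[Theorem 1.1]{Tropp12}. Let $X_i$ be independent random positive semidefinite $n\times n$ matrices with $\|X_i\|\le b$ and $\|\sum\E X_i\|\le\mu$. Then
\[
\mathbb P\Big(\Big\|\sum X_i\Big\|\ge x\Big)\le n\,2^{-x/b}\qquad(x\ge6\mu).
\]
For a nonnegative random variable $V$, write $[V]=(\E V^{2\ell})^{1/2\ell}$. If $n\le N^2$, then integrating the tail gives
\begin{equation}\label{eq:chernoff}
\Big[\Big\|\sum X_i\Big\|\Big]\ll\mu+b(\ell+\log n)\ll\mu+bL .
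\end{equation}

\begin{lemma}\label{lem:random}
We have $\E\|T(\mathbf j)\|^{4\ell}\le(e^{O(K)}\Delta)^{2\ell}$.
\end{lemma}
\begin{proof}
For a fixed matrix $X$ we have $\|X\Pi'\|^2=\|\sum_{p'}X\Pi_{p',j_{p'}}X^{\mathsf T}\|$. The summands are independent and positive semidefinite, and $\E\Pi'$ is diagonal with entries at most $1/P$. So \eqref{eq:chernoff} gives
\[
\big[\|X\Pi'\|^2\big]\ll\frac{\|X\|^2}P+L\max_{p',j'}\|X\Pi_{p',j'}\|^2 .
\]
Take $X=\bC$ and $X=\Pi_{p,j}\bC$. By Lemmas \ref{lem:norm} and \ref{lem:cells},
\begin{equation}\label{eq:oneside}
\big[\|\bC\Pi'\|^2\big]\le e^{O(K)}\Delta P,\qquad\big[\|\Pi_{p,j}\bC\Pi'\|^2\big]\le e^{O(K)}\Delta .
\end{equation}
The projections $\Pi$ and $\Pi'$ are independent, because $\cP_1$ and $\cP_2$ are disjoint. We condition on $\Pi'$, apply the same argument to $\Pi$, and use Minkowski's inequality. This gives
\[
\big[\|T(\mathbf j)\|^2\big]\ll\frac{[\|\bC\Pi'\|^2]}P+L\Big[\max_{p,j}\|\Pi_{p,j}\bC\Pi'\|^2\Big].
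\]
The maximum is over at most $2P^2$ cells, so taking it outside costs a factor $(2P^2)^{1/2\ell}\ll1$. The lemma now follows from \eqref{eq:oneside}.
\end{proof}

To pass from random residues to $\mathbf j=\mathbf 0$, we consider the partial trace
\[
W(\mathbf j)=\sum_{(z,p)\in\cV\times\cP_1}\big(T(\mathbf j)T(\mathbf j)^{\mathsf T}\big)^{2\ell}\big((z,p,1),(z,p,1)\big).
\]

\begin{lemma}\label{lem:shear}
We have $W(\mathbf 0)\ll NP^2(e^{O(K)}\Delta)^{2\ell}$.
\end{lemma}
\begin{proof}
Since $|\cV||\cP|\ll NP^2$, Lemma \ref{lem:random} gives this bound for $\E W(\mathbf j)$. It is therefore enough to show that
\begin{equation}\label{eq:transfer}
|W(\mathbf 0)-\E W(\mathbf j)|\le N^{1/10+o(1)}.
\end{equation}

Expand $W(\mathbf j)=\sum_\gamma\omega(\gamma)I_\gamma(\mathbf j)$. Here $\gamma$ runs over closed walks of $4\ell$ links that pass alternately through rows and columns $(z^{(i)},p_i,\rho_i)$, with $\rho_0=1$. The number $\omega(\gamma)\in[-1,1]$ is the product of the weights of the links. The factor $I_\gamma(\mathbf j)$ is the indicator that
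\[
z_1^{(i)}+j_{p_i}\rho_iz_2^{(i)}\equiv0\bmod p_i\quad\text{for all }i.
\]

Let $J$ be the square of the product of the $8\ell$ multipliers $s,s'$ in $\gamma$. Each $J\rho_i$ is then an integer divisible by all of these multipliers. For $n\in\Z$, define $\gamma_n$ by the shear
\[
z_1^{(i)}\longmapsto z_1^{(i)}+nJ\rho_iz_2^{(i)},
\]
leaving all other data fixed. The shear preserves $z_1^{(i)}$ modulo $z_2^{(i)}$, and hence coprimality and \eqref{eq:good}. It preserves the congruences in \eqref{eq:link}. It also preserves the integer $t$ of each link, because $s\rho=s'\rho'$. So $\gamma_n$ is a closed walk, of the same weight as $\gamma$, exactly when all its first coordinates lie in $(PA,4PA]$. This holds for $n$ in an interval $\mathcal I$ of integers. We group the walks into classes $\{\gamma_n:n\in\mathcal I\}$.

We have $I_{\gamma_n}(\mathbf j)=I_\gamma((j_p+nJ)_p)$, so $\E I_{\gamma_n}=\E I_\gamma$. The function $I_\gamma$ depends on at most $4\ell$ primes of $\cP$, none of which divides $J$. By the Chinese remainder theorem,
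\[
\sum_{n\in\mathcal I}I_{\gamma_n}(\mathbf 0)=|\mathcal I|\,\E I_\gamma+O\big((2P)^{4\ell}\big).
\]
By \eqref{eq:sizes}, each class contributes at most $N^{o(1)}$ to the left side of \eqref{eq:transfer}.

It remains to count the classes. Shear so that $0\le z_1^{(0)}<Jz_2^{(0)}$, disregarding the range of the first coordinates. There are then $O(JB^2)$ choices for $z^{(0)}$. By \eqref{eq:determined}, whose proof does not use that range, the class is determined by $z^{(0)}$, the multipliers, the primes $p_i$ and the integers $t$. Since $|t|\le8M$, the number of classes is at most $B^2P^{O(\ell)}=N^{1/10+o(1)}$. This proves \eqref{eq:transfer}.
\end{proof}

\subsection{Estimating $S_1$}

\begin{proposition}\label{prop:S1}
We have $S_1\ll e^{-K}\cN$.
\end{proposition}
\begin{proof}
The function $G$ is supported on $[1,2N]$ and is bounded by the divisor function $\tau$. For $m\in\cM$, Shiu's theorem \cite{Shiu} gives
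\[
\sum_{\substack{n\le2N\\n\equiv N\bmod m}}\tau(n)^2\ll\frac{NL^3}{\phi(m)}\ll\frac{NL^3}M.
\]
By Cauchy--Schwarz, each pair $(m,m')$ contributes $O(NL^3/M)$ to \eqref{eq:expanded}.

Two random $K$-element subsets of $\mathcal R$ share at least $k_0$ elements with probability at most $\binom K{k_0}(K/R)^{k_0}\le1/k_0!$, since $K^2\le R$. Also $\log k_0!\sim5K$. The proportion of pairs in $\cM^2$ that occur in $S_1$ is therefore at most $|\cP|^{-1}+K^2/k_0!\le e^{-4K}$, and the result follows.
\end{proof}

\subsection{Estimating $S_2$}

\begin{proposition}\label{prop:S2}
We have $S_2\ll e^{-K}\cN$.
\end{proposition}
\begin{proof}
Fix $m,m'$ with $p\ne p'$, and fix $t$. We count the solutions of
\begin{equation}\label{eq:det}
ma'b'-m'ab=Nt
\end{equation}
in the supports of $\alpha$ and $\beta$ for which $z=(pa',b)$ is not a vertex. The case of $w$ is symmetric.

If there is a solution, then $|t|\le8M=Z$. Also $t\ne0$, since $p\nmid m'ab$.  As $b$ is reduced, it is coprime to $Nt$. The congruence $sz_1b'\equiv Nt\bmod b$ then shows that $z_1$ and $b'$ are coprime to $b$, and that $\xi(z)=sb'\overline t/b$. So $z$ can fail to be a vertex only by violating \eqref{eq:good}.

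Fix $b$. The integers $b'\in(B,2B]$ are distinct modulo $b$, and every $h\le P^{1/4}$ is coprime to $b$. Hence \eqref{eq:good} fails for $O(P^{1/4}\cdot BP^{-3/4})$ values of $b'$. Given $b$ and $b'$, equation \eqref{eq:det} determines $a'$ modulo $p'b$, which leaves $O(A/(PB))$ pairs $(a,a')$. The number of solutions is thus
\[
\ll B\cdot BP^{-1/2}\cdot\frac A{PB}\ll NP^{-3/2}.
\]
By \eqref{eq:kappa}, we have $\sum_{|t|\le8M}|\kappa_1(t-m+m')|\ll HQ^3$. It follows that
\[
S_2\ll|\cM|^2HQ^3NP^{-3/2}=H^2Q^3P^{-1/2}\cN\ll e^{-K}\cN .\qedhere
\]
\end{proof}

\subsection{Estimating $S_3$}

\begin{proposition}\label{prop:S3}
We have $S_3\ll e^{-K}\cN$.
\end{proposition}
\begin{proof}
Let $T_0$ be the matrix whose rows are the pairs $(z,p)\in\cV\times\cP_1$ with $p\mid z_1$, whose columns are the pairs $(w,p')\in\cV\times\cP_2$ with $p'\mid w_1$, and whose entries are the total weights of the links. It has $O(NP)$ rows and columns. Put
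\[
x(z,p)=\alpha(z_1/p)\beta(z_2),\qquad x'(w,p')=\alpha(w_1/p')\beta(w_2).
\]
Then $S_3$ is four times the average of $x^{\mathsf T}T_0x'$ over all partitions $\cP=\cP_1\sqcup\cP_2$. It suffices to bound this form for each partition.

Write $T=T(\mathbf 0)$. A link changes the exponent of each prime in $\rho$ by at most one, so a walk of $2\ell$ links starting at $\rho=1$ stays in $\Gamma$. For rows $v=(z,p)$ and $v^*=(z^*,p^*)$ of $T_0$, we therefore have
\[
(T_0T_0^{\mathsf T})^\ell(v,v^*)=\sum_{\rho\in\Gamma}(TT^{\mathsf T})^\ell\big((v,1),(v^*,\rho)\big).
\]
A term on the right vanishes unless $\sigma(z^*)=\rho\sigma(z)$. By Lemma \ref{lem:count}, for each $v$ this leaves at most $9P^2|\Gamma|=e^{O(y)}$ pairs $(v^*,\rho)$. The sum of the squares of these terms over $v,v^*,\rho$ is $W(\mathbf 0)$. By Cauchy--Schwarz and Lemma \ref{lem:shear},
\[
x^{\mathsf T}(T_0T_0^{\mathsf T})^\ell x\le\big(NPe^{O(y)}\big)^{1/2}W(\mathbf 0)^{1/2}\le NP\big(e^{O(K)}\Delta\big)^\ell,
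\]
where we used $|x(v)|\le1$ and $\log P\le y\le K\ell$.

The matrix $T_0T_0^{\mathsf T}$ is positive semidefinite, so H\"older's inequality in an eigenbasis gives
\[
\|T_0^{\mathsf T}x\|^2\le\|x\|^{2-2/\ell}\big(x^{\mathsf T}(T_0T_0^{\mathsf T})^\ell x\big)^{1/\ell}\le NPe^{O(K)}\Delta .
\]
Hence $|x^{\mathsf T}T_0x'|\le NPe^{O(K)}\Delta^{1/2}$. By \eqref{eq:cN} this is at most $e^{O(K)}\Delta^{-1/2}\cN$, and \eqref{eq:Delta} completes the proof.
\end{proof}

\section{Character sum estimates}\label{sec:characters}

By the explicit formula \cite[Chapters 19--20]{Davenport}, Theorem \ref{thm:qrh} implies that for every character $\chi$ modulo $k$ and every $X\ge2$,
\begin{equation}\label{eq:pnt}
\sum_{p\le X}\chi(p)\log p=\mathbf 1_{\chi\text{ principal}}\,X+O\big(X^{7/8}\log^2(2kX)\big).
\end{equation}
We apply this first to the major arcs and then to the weights.

\subsection{Estimating $S_4$}\label{sec:S4}

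\begin{proposition}\label{prop:S4}
We have $S_4\ll e^{-K}\cN$.
\end{proposition}
\begin{proof}
Fix $(s,s')$ and $\theta=c/k+\eta$ with $k\le Q$ and $|\eta|\le Q/P$. Writing $t=(mn'-m'n)/N$, define
\[
\Sigma(\theta)=\sum_{p\ne p'}\ \sum_{\substack{n,n':\ t\in\Z\\s\mid N-n,\ s'\mid N-n'}}G(n)G(n')\,e\big(\theta(t-m+m')\big).
\]
We will show that
\begin{equation}\label{eq:major}
\Sigma(\theta)\ll NP^2Q^{-4}.
\end{equation}
Integrating over $\mathfrak M$ and summing over $(s,s')$ then gives $S_4\ll NPH^2/Q$, which suffices by \eqref{eq:cN}.

For fixed $m,m'$, the condition $t\in\Z$ pairs each $n\le2N$ with at most two $n'\le2N$, and conversely. So the inner sum, taken with absolute values, is
\begin{equation}\label{eq:trivial}
\ll\sum_nG(n)^2\ll NL^3 .
\end{equation}
In particular, we may add the terms $p=p'$ at a cost of $O(NPL^3)$.

Divide the ranges $(P,2P]$ of $p,p'$ and $(0,2N]$ of $n,n'$ into $\lceil Q^7\rceil$ equal intervals each. On a product of such intervals, $\eta(t-m+m')$ varies by $O(HQ^{-6})$. By \eqref{eq:trivial}, replacing it by a constant on each product costs $O(NP^2Q^{-4})$ in total.

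Next, split all four variables into residue classes modulo $k'=kss'\le Q^2$. Since $\gcd(k',N)=1$, these classes determine $t\bmod k$. They also determine whether the conditions modulo $s$ and $s'$ hold. We are left with $O(Q^{36})$ sums of the form
\[
\sum_{p,p',n,n'}G(n)G(n')\,\mathbf 1_{spn'\equiv s'p'n\bmod N},
\]
in which each variable is restricted to an interval and to a class modulo $k'$. All variables are coprime to $N$, so such a sum is bounded by
\[
\frac1{\phi(N)}\sum_{\chi\bmod N}\Big|\sum_p\chi(p)\Big|\Big|\sum_{p'}\chi(p')\Big|\Big|\sum_nG(n)\chi(n)\Big|\Big|\sum_{n'}G(n')\chi(n')\Big|.
\]

For the principal character, we write $n=ab$ and apply \eqref{eq:hyp} for each $b$. This shows that the sums over $n$ and $n'$ are $O(N/P)$, so the contribution is $O(N^2/\phi(N))=O(NL)$.

If $\chi$ is nonprincipal, then so is $\chi\psi$ for every character $\psi$ modulo $k'$. By \eqref{eq:pnt} and partial summation, each sum over primes is $O(P^{7/8}L^2)$. By orthogonality,
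\[
\frac1{\phi(N)}\sum_{\chi\bmod N}\Big|\sum_nG(n)\chi(n)\Big|^2\le2\sum_nG(n)^2\ll NL^3 .
\]
So the nonprincipal characters contribute $O(NP^{7/4}L^7)$. The total is $O(Q^{36}NP^{7/4}L^7)$. Since $P^{1/4}=Q^{50}$, this proves \eqref{eq:major}.
\end{proof}

\subsection{Estimating the weights}\label{sec:weights}

We use the fundamental lemma of the sieve \cite[Chapter 6]{IK} in the following form. Suppose that a nonnegative sequence has mass $\mathcal Xg(d)+r_d$ on the multiples of $d$, for each squarefree $Z$-smooth $d$. Suppose that $g$ is multiplicative, with $0\le g(\pi)\le\min(1/2,2/\pi)$. Then for large $\nu$, the mass on integers with no prime factor up to $Z$ is
\begin{equation}\label{eq:sieve}
\mathcal X\prod_{\pi\le Z}(1-g(\pi))\,\big(1+O(e^{-\nu})\big)+O\Big(\sum_{d\le Z^\nu}|r_d|\Big).
\end{equation}
We take $Z^\nu=N^{1/20}$. Then $\nu/\log P\to\infty$ by \eqref{eq:sizes}.

\begin{proof}[Proof of Lemma \ref{lem:weights}]
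We begin with two estimates for $f_X$. By \eqref{eq:pnt} we have $|\mathcal Q_X|\asymp X^{1/u}/\log X$. Since $u\ll L^{1/2}/L_2^3$, we have $L^{u}=e^{o(K)}$, and so
\begin{equation}\label{eq:mass}
|f_X|=\frac{|\mathcal Q_X|^u}{u!}\ge Xe^{-o(K)}.
\end{equation}
For a nonprincipal character $\chi$ of modulus at most $N$, \eqref{eq:pnt} also gives
\begin{equation}\label{eq:fchar}
\Big|\sum_nf_X(n)\chi(n)\Big|=\frac1{u!}\Big|\sum_{p\in\mathcal Q_X}\chi(p)\Big|^u\le|f_X|X^{-1/8}L^{4u}.
\end{equation}

\emph{The size of the weights.} By \eqref{eq:mass}, we have $\alpha_1\le2DL/|f_D|\le e^{o(K)}$. Also $\alpha_0\ll\log Z\le L$. This proves the first assertion.

\emph{The condition \eqref{eq:hyp}.} We may assume that $I\subset(A,2A]$. We may also assume that $\gcd(c,k)=1$, since otherwise both weights vanish on the class. Applying \eqref{eq:pnt} to the prime $p\asymp Y^{1/2}$ for each $d$, we get
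\[
\sum_{\substack{a\in I\\a\equiv c\bmod k}}\alpha_1(a)=\frac{|I|}{\phi(k)}+O\big(AY^{-1/16}L^2\big).
\]
For $\alpha_0$, apply \eqref{eq:sieve} to the progression, with $\mathcal X=|I|/k$, $g(\pi)=\mathbf 1_{\pi\nmid k}/\pi$ and $r_d=O(1)$. At most $2AL/Y$ integers up to $2A$ have a factor in common with $N$. Hence
\[
\sum_{\substack{a\in I\\a\equiv c\bmod k}}\alpha_0(a)=\frac{|I|}{\phi(k)}+O\big(Ae^{-\nu}+N^{1/20}L+AL^2/Y\big).
\]
All the error terms are $o(A/P)$, which proves the second assertion.

\emph{The lower bound for $\Sigma_0$.} Write $f=f_{X_0}$. Fix $m\in\cM$ and $b$ in the support of $\beta$. If $f(q)\ne0$, then $2mq\le0.12N$ and $\gcd(2mq,N)=1$. Since $B<b\le3B/2$, the quotient $(N-2mq)/b$ lies in $(A,2A]$. It is a reduced integer whenever $b\mid N-2mq$ and $N-2mq$ has no prime factor up to $Z$. In that case $\alpha_0$ takes a value of at least $1$ there.

Let $F_b$ be the sum of $f(q)$ over $q$ coprime to $b$. At most $L$ primes of $\mathcal Q_{X_0}$ divide $b$, so $F_b\ge|f|/2$. Let $d\le N^{1/20}$ be squarefree and $Z$-smooth. By \eqref{eq:fchar} and orthogonality,
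\[
\sum_{q:\ bd\mid N-2mq}f(q)=\mathbf 1_{\gcd(d,2m)=1}\frac{F_b}{\phi(b)\phi(d)}+O\big(|f|N^{-1/9}\big).
\]
We apply \eqref{eq:sieve} with $\mathcal X=F_b/\phi(b)$ and $g(\pi)=\mathbf 1_{\pi\nmid2m}/(\pi-1)$. The main term is $\gg|f|/(BL)$. The remainder is $O(|f|N^{1/20-1/9})$, which is of smaller order. Summing over $m$ and $b$ and using \eqref{eq:mass}, we conclude that
\[
\Sigma_0\gg\frac{|\cM|\,|f_B|\,|f|}{BL}\ge e^{-o(K)}\frac{|\cM|N}M .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Balog} A. Balog, \emph{On additive representation of integers}, Acta Math. Hungar. \textbf{54} (1989), 297--301.

\bibitem{BS} A. Balog and A. S\'ark\"ozy, \emph{On sums of integers having small prime factors, I}, Studia Sci. Math. Hungar. \textbf{19} (1984), 35--47.

\bibitem{Davenport} H. Davenport, \emph{Multiplicative number theory}, 3rd ed., Springer, 2000.

\bibitem{EG} P. Erd\H{o}s and R. L. Graham, \emph{Old and new problems and results in combinatorial number theory}, Monogr. Enseign. Math. 28, Geneva, 1980.

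\bibitem{Harper} A. J. Harper, \emph{Minor arcs, mean values, and restriction theory for exponential sums over smooth numbers}, Compos. Math. \textbf{152} (2016), 1121--1158.

\bibitem{HR} H. A. Helfgott and M. Radziwi\l\l, \emph{Expansion, divisibility and parity}, arXiv:2103.06853.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{QRH} OpenAI, \emph{The quasi-Riemann hypothesis}, preprint, 2026, github.com/openai/math.

\bibitem{Dilation} OpenAI, \emph{Weighted dilation graphs, smooth shifted primes and totient fibers}, preprint, 2026, github.com/openai/math.

\bibitem{PD} OpenAI, companion preprint to \cite{Dilation} on the Poisson--Dirichlet law for prime predecessors, 2026, github.com/openai/math.

\bibitem{Pilatte} C. Pilatte, \emph{Improved bounds for the two-point logarithmic Chowla conjecture}, arXiv:2310.19357.

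\bibitem{RV} M. Rudelson and R. Vershynin, \emph{Sampling from large matrices: an approach through geometric functional analysis}, J. ACM \textbf{54} (2007), Art. 21.

\bibitem{Sarkozy} A. S\'ark\"ozy, \emph{Unsolved problems in number theory}, Period. Math. Hungar. \textbf{42} (2001), 17--35.

\bibitem{Shiu} P. Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. \textbf{313} (1980), 161--170.

\bibitem{Tropp08} J. A. Tropp, \emph{Norms of random submatrices and sparse approximation}, C. R. Math. Acad. Sci. Paris \textbf{346} (2008), 1271--1274.

\bibitem{Tropp12} J. A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

\bibitem{Walsh} M. N. Walsh, \emph{Shifted convolutions of divisor functions}, arXiv:2610.40439.

\end{thebibliography}
\end{document}
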